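# No dichotomy for surjective constraint satisfaction, surjective colouring, or compaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Surjectivity is the global cardinality constraint "every value is used at least once". We give a finite constraint language on four elements whose surjective CSP is complete for polynomial time with O(log² n) nondeterministic bits. This problem is neither in P nor NP-complete unless 3-SAT can be solved in time 2^{O(√n)}. The same holds for Surjective H-Colouring and H-Compaction, where H is a fixed graph that can be chosen reflexive or bipartite. Assuming only P ≠ NP, we also separate surjective colouring from compaction, and compaction from retraction.

## 1. Introduction

### Previous results

For a finite set Γ of relations on a finite domain, CSP(Γ) is in P or NP-complete (Bulatov [2], Zhuk [17]). Bulatov and Marx [3] proved a dichotomy for the version in which the input prescribes how often each value is used. Their hardness proofs need the freedom to choose these numbers. They do not cover the most basic fixed cardinality requirement, that every value be used. The resulting problem is the *surjective CSP*, SCSP(Γ).

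For a fixed graph H, there are three closely related problems about an input graph G.

- Surj(H): is there a vertex-surjective homomorphism G → H?
- Comp(H): is there a *compaction*, that is, a homomorphism G → H covering all vertices and all non-loop edges?
- Ret(H): given H as an induced subgraph of G, is there a homomorphism G → H that is the identity on H?

Classifying SCSP, Surj and Comp is a long-standing problem; see the survey [1]. Dichotomies are known for the Boolean SCSP [5], for Surj on trees with loops allowed [9], and for Surj and Comp on graphs with at most four vertices [8, 16]. They also hold for the counting versions [4, 7]. To my knowledge, every decision problem in these families classified so far is in P or NP-complete.

Surj(H) reduces to Comp(H), which reduces to Ret(H), under Turing reductions [1, 15]. Since Ret(H) is a CSP, converse reductions would give dichotomies for all three.

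- Whether Comp and Ret are equivalent is a question going back to Winkler (see [15]).
- The equivalence of Surj and Comp was conjectured by Winkler, Vikas and others (see [18]).
- Golovach et al. [8] call the equivalence of the three problems a major open problem.

Chen conjectured similarly that SCSP(Γ) is equivalent to CSP(Γ) with constants. Zhuk [18] refuted this with a 5-ary relation whose surjective problem is in P. This left the dichotomy question open. He also asked whether Chen's conjecture holds for binary relations [18, Questions 1 and 2].

### New results

Let β₂P be the class of languages accepted in polynomial time with O(log² n) nondeterministic bits [10, 13]. It satisfies P ⊆ β₂P ⊆ NP ∩ DTIME(n^{O(log n)}). Completeness refers to polynomial-time many-one reductions. A graph is *reflexive* if every vertex has a loop.

**Theorem 1.** There is a set Γ of four relations on a four-element domain such that SCSP(Γ) is β₂P-complete.

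**Theorem 2.** There are connected reflexive graphs H₀, H₁, H₂, and also connected bipartite graphs H₀, H₁, H₂, such that:

- (a) Surj(H₀) and Comp(H₀) are β₂P-complete;
- (b) Surj(H₁) and Comp(H₁) are in P, and Ret(H₁) is NP-complete;
- (c) Surj(H₂) is in P, and Comp(H₂) is NP-complete.

Both theorems are unconditional. If P ≠ NP, parts (b) and (c) answer all the equivalence questions above in the negative, including Zhuk's two questions.

**Corollary 3.** The problems in Theorems 1 and 2(a) are neither in P nor NP-hard, under either of these assumptions:

1. 3-SAT on n variables has no 2^{O(√n)}-time algorithm;
2. FPT ≠ W[1] and NP ⊄ DTIME(n^{O(log n)}).

*Proof.* If one of the problems is NP-hard, then NP ⊆ DTIME(n^{O(log n)}), contradicting both assumptions. If one is in P, then β₂P = P. Padding a formula to length 2^{√n} then solves 3-SAT in time 2^{O(√n)}. Padding a k-Clique instance to length at least 2^k solves it in time 2^{O(k)}n^{O(1)}. ∎

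The Exponential Time Hypothesis is not used. Assumption 1 follows from the Satisfiability Hypothesis of Stearns and Hunt [14], which survives the recently announced subexponential algorithms for 3-SAT [12].

### The idea

We arrange that an instance has an easy surjective solution unless, roughly, every pair x, y of variables has a "product" z. Any two of x, y, z being true force the third. Then k independent choices require about 2^k variables, so a solution is described by O(log n) variables. Yet the subgroups of an elementary abelian 2-group satisfy all these constraints and carry Θ(log² n) bits.

The doubling argument resembles Tarjan's generator argument for group isomorphism [11]. The graph construction uses the correspondence between Horn rules and homomorphism problems, in the spirit of Feder and Vardi [6]. Pendant paths have been used before to control surjective homomorphisms [1]. The proofs below do not rely on any of these results.

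## 2. A complete problem

The following problem is β₂P-complete: given 2^d in unary, with d ≥ 1, and a Boolean circuit C with d² inputs, decide whether C is satisfiable. Indeed, for a β₂P machine and an input of length n, the verification of the guessed bits is such a circuit with d = O(log n).

Put V = 𝔽₂^d × 𝔽₂^d. In polynomial time we build a circuit C′ with one input for each element of V. For i = 1, …, d, it finds the first z for which input (e_i, z) is true, taking z = 0 if there is none. It uses z as column i of a matrix M, and outputs C(M). The set {(u, Mu) : u ∈ 𝔽₂^d} is a subgroup, and its indicator vector is decoded to M. Hence:

**(∗)** If C′ is satisfiable, so is C. If C is satisfiable, then C′ accepts the indicator vector of a subgroup W ≤ V of order 2^d.

## 3. Proof of Theorem 1

The domain is {0, 1, a, b}, and Γ consists of these relations.

- Q(x,y,z): (x,y) ≠ (a,b), and the number of 1s among x, y, z is not exactly two.
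- I(m,x,p,q): m,p,q ∈ {0,a}; if m = a and x = 1 then p = a; if m = a and x ≠ 1 then q = a.
- A(p,q,r): p,q,r ∈ {0,a}; if p = q = a then r = a.
- O(p): p = 0.

### Hardness

Write ¬C′ as a circuit of binary AND and OR gates whose inputs are literals. Take a variable x_v for each v ∈ V. Take also a variable, called a *wire*, for each literal and each gate, and one further wire m. Impose:

- Q(x_u, x_v, x_{u+v}) for all u, v ∈ V;
- I(m, x_v, p_v, q_v), where p_v and q_v are the positive and negative literals of input v;
- A(p,q,r) for each gate r = p ∧ q, and both A(p,p,r) and A(q,q,r) for each gate r = p ∨ q;
- A(w,w,m) for every wire w;
- O(w) for the output wire w.

Suppose C is satisfiable, and take W from (∗). Set x_v = 1 for v ∈ W. At least two of the x_v remain; set one to b and the rest to 0. Set m and the true wires to a, and the false wires to 0. This is a surjective solution.

Conversely, take a surjective solution. Wires have values in {0,a}, so some x_v equals b. By Q, no x_u equals a. Hence some wire equals a, and therefore m = a. Evaluate ¬C′ on the indicator vector of {v : x_v = 1}. By I and A, every true wire has value a. The output wire has value 0, so C′ accepts, and C is satisfiable.

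### Membership in β₂P

Consider any instance with n variables. Call a set of variables *closed* if no Q-constraint has exactly two of its three positions in the set. Every set F lies in a least closed set cl(F), which is computable in polynomial time.

Let φ be a surjective solution. The set T = φ⁻¹(1) is closed. Given T and variables x, y with φ(x) = a and φ(y) = b, we can construct a surjective solution in polynomial time:

- give T the value 1 and y the value b;
- give the value a to x and to everything then forced by the implications in I and A;
- give the remaining variables the value 0.

This assignment arises from φ by changing some values a and b to 0. So it satisfies Q, O and the restrictions to {0,a}. It satisfies the implications by construction.

It therefore suffices to show that *some* surjective solution has a set of 1s generated by O(log n) variables. The machine guesses these generators, together with x and y.

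Let {g₀, …, g_k} be an inclusion-minimal set with closure T, and put T₀ = cl({g₀}).

**Case 1: some distinct x, y ∈ T∖T₀ occur in no constraint of the form Q(x,y,z).** Give T₀ the value 1, x the value a, y the value b, and all other variables the value 0. This assignment is surjective, since there are variables outside T. It satisfies every Q-constraint. Variables of T occur only in Q and in the second position of I, so all other positions receive 0. Thus I, A and O hold too. This solution needs one generator.

**Case 2: all distinct x, y ∈ T∖T₀ occur in some Q(x,y,z).** For 1 ≤ j ≤ k, let T_j be the closure of all the generators except g_j. Then T₀ ⊆ T_j and g_j ∉ T_j. For every nonempty J ⊆ {1, …, k} we find z_J ∈ T such that

z_J ∉ T_j if and only if j ∈ J  (1 ≤ j ≤ k).

For J = {i} take g_i. Given z_J and i ∉ J, the variables z_J and g_i lie outside T₀. They are distinct because z_J ∈ T_i. So there is a constraint Q(z_J, g_i, z), and z ∈ T.

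If j ∉ J ∪ {i}, then both z_J and g_i lie in T_j, so z does too. Otherwise exactly one of them lies in T_j, so z does not. Thus z serves for J ∪ {i}.

The variables z_J are distinct. Hence 2^k − 1 ≤ n, and T has O(log n) generators. ∎

## 4. The graphs

We construct H_κ for κ ∈ {0,1,2}, treating the reflexive and bipartite versions together. Most vertices of H_κ are sets of facts, and adjacency expresses Horn rules. Two further vertices a and b play the same role as in Section 3.

### 4.1 Facts and rules

Throughout, Z and Z′ range over {X,Y}, and Z̄ is the letter other than Z. In this section σ, τ ∈ {0,1} and j ∈ {1,2}. The *facts* are:

- the *sorts* X, Y, R, U, F_X, F_Y, L₁, L₂, L₃, N;
- s_{j,0}, s_{j,1}, s_{j,2} for each sort s;
- near, read, key, key′, ok_X, ok_Y, extra, ⊥;
- the *bit facts* f^σ, for f among val, pick, in_X, in_Y, out_X, out_Y, arg₁, arg₂.

We write R\* for the three facts R, ok_X, ok_Y.

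Consider a labelling of the vertices of a graph by sets of facts. Say that v is *next to* u if they are equal or adjacent. The rule "P | P′ ⇒ f" means: if u has all facts in P, and some vertex next to u has all facts in P′, then u has f. A dash denotes the empty list.

1. – | s_{j,e} ⇒ s_{j,e−1} for e = 1, 2;  s_{1,0}, s_{2,0} | – ⇒ s;  – | key′ ⇒ key.
2. – | Z ⇒ near.
3. F_Z | near ⇒ ok_Z;  U | F_Z, ok_Z ⇒ ok_Z;  R | U, ok_Z ⇒ ok_Z.
4. – | R\* ⇒ read.
5. R\* | pick^σ ⇒ val^σ.
6. R\* | out_X^σ, out_Y^τ ⇒ val^{στ}, for (σ,τ) ≠ (0,0).
7. s′ | s, val^σ ⇒ val^σ, for (s,s′) among (R,U), (U,F_X), (U,F_Y), (R,L₁), (R,L₂), (N,L₃), (L₃,R).
8. – | F_Z, val^σ ⇒ in_Z^σ;  Z | in_{Z′}^σ ⇒ out_Z^σ;  – | Z, out_Z^σ ⇒ out_Z^σ.
9. N | L_j, val^σ ⇒ arg_j^σ;  N, arg₁^σ, arg₂^τ | – ⇒ val^{1−στ}.
10. F_Z | extra ⇒ ⊥.

Informally, a bit travels from R through U, F_Z and one unsorted vertex to a vertex of sort Z. The fact ok_Z travels backwards and certifies that this path exists. Rule 6 replaces the relation Q, and rule 9 is a NAND gate. Note that bit facts are used only to derive other bit facts.

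Write ⟨f, g, …⟩ for the set {near, f, g, …}, so that ⟨ ⟩ = {near}. Put o_Z = ⟨Z, Z_{1,0}, Z_{2,0}⟩. A set of facts is *admissible* if it satisfies the following conditions.

- **(A1)** It does not contain ⊥, two sorts, or a pair f⁰, f¹.
- **(A2)** If it contains near, it is a subset of one of the sets

  o_Z ∪ {out_Z^σ},  ⟨Z_{j,1}, Z_{j,0}, out_Z^σ⟩,  ⟨in_Z^σ, out_Z^σ⟩,

  ⟨read, out_X^σ, out_Y^τ⟩,  ⟨read, key, pick^σ⟩,  ⟨extra⟩.
- **(A3)** If κ ≠ 0, it does not contain both out_X¹ and out_Y¹.

Subsets of admissible sets are admissible. A *model* on a graph is a labelling by admissible sets that satisfies all the rules.

### 4.2 The target graph

A *type* is the label of a model on a single vertex. Two types are adjacent if they form a model on a single edge. Each rule involves at most two vertices, so the models on G are exactly the homomorphisms from G to this reflexive graph of types.

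In the **reflexive version**, let B be the component of the empty type.

In the **bipartite version**, take a copy of each type on side 0. Take a copy on side 1 of each type containing neither of the sorts X, Y. Join copies on opposite sides when their types are adjacent. Let B be the component containing the two copies of the empty type. We usually suppress the side.

Define the following sets of types, where j and σ take all their values:

Ω_X = { ⟨ ⟩, ⟨X_{j,0}⟩, ⟨X_{j,1}, X_{j,0}⟩, ⟨read, out_Y^σ⟩, ⟨read, key, pick^σ⟩ },

Ω_Y = { ⟨ ⟩, ⟨Y_{j,0}⟩, ⟨Y_{j,1}, Y_{j,0}⟩, ⟨read, out_X^σ⟩ }.

If κ = 2, add ⟨extra⟩ to Ω_X. Every member of Ω_Z is adjacent to o_Z, and ⟨ ⟩ is adjacent to the empty type. So all these types lie in B, with o_Z on side 0 and Ω_Z on side 1. No member of Ω_Z contains a sort, and Ω_X ∩ Ω_Y = {⟨ ⟩}.

Form H⁻ from B by adding a vertex a with neighbourhood Ω_X and a vertex b with neighbourhood Ω_Y. In the reflexive version these vertices, and all those added below, also get loops. The map a ↦ o_X, b ↦ o_Y retracts H⁻ onto B.

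Finally, let c₁, …, c_p be the vertices of B, and put Δ = diam(B) + 6. Attach to each c_i a pendant path of length ℓ_i = (2p+i)Δ. The result is H = H_κ.

There is a retraction ρ: H → H⁻. In the reflexive version it sends the path at c_i to c_i. In the bipartite version it folds that path onto an edge of B at c_i.

### 4.3 Raising labels

A *raise* replaces a label t containing near by a label t′ ⊇ t in Ω_X ∪ Ω_Y, subject to two conditions:

- t′∖t contains neither extra nor any Z_{j,1};
- t′∖t contains a pick fact only if read ∉ t.

**Lemma 4.** Performing raises at any set of vertices of a model gives a model.

*Proof.* The new labels are admissible. We check that no rule acquires a new application. The new facts are among read, key, Z_{j,0}, out_Z^σ and pick^σ.

The facts read and key are never premises. The fact Z_{j,0} is a premise only together with Z_{3−j,0} at the same vertex. The fact out_Z^σ is a premise only together with Z or an out_Z̄ fact at the same vertex. No member of Ω_X ∪ Ω_Y contains any such pair.

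Finally, pick^σ at v is a premise only if a vertex next to v has R\*. In that case v already had read, by rule 4, so no pick fact was added. ∎

## 5. Upper bounds

**Proposition 5.** Surj(H₀) and Comp(H₀) are in β₂P. Surj(H₁), Comp(H₁) and Surj(H₂) are in P.

Let G have n vertices, and let φ: G → H be a solution of the problem in question. We show that some solution can be computed in polynomial time from O(log n) guessed vertices and O(1) further bits. For κ ≠ 0, O(1) guessed vertices suffice. The machine checks the map it produces, so this proves the proposition.

### 5.1 Pinning

Choose a set Π of O(1) vertices containing a preimage of each vertex of H. For compaction, include also the ends of a preimage of each non-loop edge. Guess Π and the restriction of φ to Π.

We first dispose of the pendant paths. Measure depth on such a path from its root c_i. Suppose that u ∈ Π is mapped to depth e ≥ 1 and that dist(u,v) ≤ e. Then φ(v) lies on the same path, at depth at least e − dist(u,v). For each such v, let δ(v) be the largest of these lower bounds, and colour v by the vertex at depth δ(v) on that path.

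If δ(v) > 0, every neighbour of v is coloured on the same path, at a depth differing by at most one. In the bipartite version δ(v) has the same parity as the depth of φ(v), so the difference is exactly one. Vertices of Π that are coloured in this way receive their φ-colours.

Delete the vertices with δ(v) > 0, obtaining G′. Call a vertex of G′ *pinned* if it lies in Π or has δ(v) = 0. Let φ′ be the restriction of ρφ to G′. We know φ′ on the pinned vertices: on those with δ(v) = 0, it is the root of the path. It now suffices to construct a homomorphism G′ → H⁻ of one of two kinds.

- **(I)** It agrees with φ′ on all pinned vertices.
- **(II)** It agrees with φ′ on the pinned vertices not coloured a or b. It also covers all non-loop edges at a and b, except possibly the edge from a to ⟨extra⟩.

Either extends to a solution on G. The exceptional edge exists only for κ = 2, where we consider only Surj.

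### 5.2 The least model and its choices

Let ψ be the model obtained from φ′ by replacing a with o_X and b with o_Y. Let μ be the least labelling that satisfies the rules and contains ψ(v) at each pinned v. It is computable in polynomial time. Since μ ⊆ ψ pointwise, μ is a model and equals ψ on the pinned vertices. By minimality:

**(†)** Every fact of μ at an unpinned vertex is the conclusion of a rule whose premises hold in μ.

The models we output have the same sorts as μ, agree with μ on pinned vertices, and are empty on components with no pinned vertex. Each therefore defines a homomorphism to B. In the bipartite version, the pinned vertices determine the sides in their components, and other components are 2-coloured arbitrarily.

A *Z-cluster* is a component of the subgraph induced by the vertices having sort Z in μ. Its *boundary* consists of its neighbours outside it. If a model labels the boundary of an X-cluster with members of Ω_X, we may recolour the whole cluster a. Likewise, we may recolour a Y-cluster b if its boundary labels lie in Ω_Y.

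Call a cluster *anchored* if it contains a pinned vertex coloured a or b. Since Ω_Z contains no sorts, φ′ gives this colour to the whole cluster.

Let S be the set of boundary vertices of anchored X-clusters that have both key and read in μ. For h ∈ S we have φ′(h) ∈ Ω_X ∪ {a} and key ∈ ψ(h). Hence ψ(h) = ⟨read, key, pick^σ⟩ for some σ. Put α\*(h) = σ.

For a partial map α from S to {0,1}, let μ_α be obtained from μ by adding pick^{α(h)} at each h in the domain of α and closing under the rules. It differs from μ only in bit facts. Call α *consistent* if μ_α is a model that equals μ on pinned vertices. Consistency can be tested in polynomial time and is preserved by restriction. The map α\* is consistent, because μ_{α\*} ⊆ ψ.

**Lemma 6.** From α\* one can compute a homomorphism of kind (I) in polynomial time.

*Proof.* Put ν = μ_{α\*}. Let v be on the boundary of an anchored Z-cluster. Then ψ(v) ∈ Ω_Z ∪ {o_Z}. The type ν(v) ⊆ ψ(v) contains near but not Z.

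If read ∉ ψ(v), inspection of Ω_Z shows that ν(v) ∈ Ω_Z already.

If read ∈ ψ(v), then ν(v) can be raised to ψ(v), unless ψ(v) has a pick fact while ν(v) has read and no pick fact. In that case Z = X and v ∉ S. So ν(v) = ⟨read⟩, which can be raised to ⟨read, out_Y⁰⟩.

Thus every boundary label not in Ω_Z has a raise into Ω_Z. Choose any such raise. No pinned vertex needs one, since there ν(v) = ψ(v). A vertex on the boundaries of both an anchored X-cluster and an anchored Y-cluster needs none either, since its label is ⟨ ⟩. Apply Lemma 4 and recolour the anchored clusters a and b. ∎

Let S¹ = {h ∈ S : α\*(h) = 1}. Define the *closure* of F ⊆ S¹ by repeating the following step: add h ∈ S∖F to F if the map sending F to 1 and h to 0 is inconsistent. This operation is monotone and computable in polynomial time. It stays inside S¹, since restrictions of α\* are consistent.

Let {g₁, …, g_k} be an inclusion-minimal set with closure S¹. Guessing this set determines α\*. By Lemma 6, it remains to prove the following.

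**Lemma 7.** At least one of the following holds:

- a homomorphism of kind (II) can be computed from O(1) further guessed vertices;
- k ≤ 7(log₂ n + 2), and moreover k < 14 if κ ≠ 0.

### 5.3 Proof of Lemma 7

Let α₀ send all of g₁, …, g_k to 1. For 1 ≤ i ≤ k, let α_i send g_i to 0 and the other generators to 1. The map α₀ is a restriction of α\*, so it is consistent. Each other α_i is consistent by minimality of the generating set.

Let J ⊆ {1, …, k} be nonempty. Say that f *follows J at v* if, for 0 ≤ i ≤ k, the label μ_{α_i}(v) contains f⁰ when i ∈ J and f¹ when i ∉ J. By (A1), f follows at most one set at v. If it follows one, then **v is unpinned**, because both bits occur.

A *Z-port for J* is an edge wx such that x has sort Z in μ and in_Z follows J at w. Call w its *entry*. The cluster of the port is the cluster of x.

**Claim A.** If r has R\* in μ and val follows J at r, then J has an X-port and a Y-port.

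*Proof.* Fix Z. The vertex r is unpinned and has only the sort R. By (†) and rule 3, some u next to r has U and ok_Z. By rule 7, val follows J at u.

The same argument gives a vertex u′ next to u with F_Z and ok_Z, at which val follows J. Applied once more, it gives a vertex w next to u′ with near. By rule 8, in_Z follows J at w.

So w is unpinned. By (†), some x next to w has a sort Z′ ∈ {X,Y}. By rule 8, out_{Z′} follows J at x and at w. Now (A2) at w shows that Z′ = Z and that w has no sort. In particular w ≠ x. ∎

The fact pick follows {i} at g_i, and g_i has read. By (†), some vertex next to g_i has R\*. Rule 5 and Claim A show that **every singleton has ports of both kinds**.

**Claim B.** Let wx be a Z-port for J, with cluster K. Then out_Z follows J throughout K and its boundary. Moreover, in μ:

1. every boundary label lies in Ω_Z or can be raised to some ⟨read, out_Z̄^σ⟩;
2. w has label ⟨ ⟩;
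3. both labels ⟨Z_{j,1}, Z_{j,0}⟩, for j = 1, 2, occur on the boundary.

*Proof.* The first assertion follows from rule 8. All the vertices concerned have near, by rule 2. So each of their μ-labels is contained in a set listed in (A2) having out_Z⁰, and also in one having out_Z¹. It is therefore contained in o_Z, in some ⟨Z_{j,1}, Z_{j,0}⟩, or in some ⟨read, out_Z̄^σ⟩. Boundary labels are types without the sort Z, which gives (1).

The label of w is contained in ⟨in_Z^σ, out_Z^σ⟩ for both values of σ, which gives (2).

Finally, x is unpinned. By (†) and rule 1, for each j some vertex next to x has Z_{j,1}. Its label must be ⟨Z_{j,1}, Z_{j,0}⟩, which gives (3). ∎

Fix an X-port for every set J that has one, and a Y-port for every singleton. For such a J and an index i ∉ J, call J and i *linked* if the X-cluster of J and the Y-cluster of {i} have a common boundary vertex q with read ∈ μ(q).

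**Claim C.** If J and i are linked, then κ = 0, and J ∪ {i} has an X-port.

*Proof.* At q, out_X follows J and out_Y follows {i}. Under α₀ both bits are 1, so κ = 0 by (A3). The vertex q is unpinned, so some r next to q has R\*. Since i ∉ J, the two bits at q are never both 0. By rule 6, val follows J ∪ {i} at r. Apply Claim A. ∎

**Claim D.** Suppose there are seven distinct sets with X-ports, and seven indices outside all these sets, with no set linked to any of the indices. Then a homomorphism of kind (II) can be computed from the fourteen ports.

*Proof.* Suppose v is next to both a chosen X-cluster and a chosen Y-cluster. Then out_X and out_Y each follow a set at v. By (A2), μ(v) ⊆ ⟨read⟩, and v is not an entry. So v is a boundary vertex of both clusters. Since there are no links, μ(v) = ⟨ ⟩, which lies in both Ω_X and Ω_Y.

The seven entries of each kind are distinct and have label ⟨ ⟩. Apart from ⟨extra⟩ and the two types ⟨Z_{j,1}, Z_{j,0}⟩, the set Ω_Z has at most seven members. Starting from μ, raise the entries of the Z-ports so that all these members occur. Raise the other boundary labels where necessary, as in Claim B(1).

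By Lemma 4 this gives a model. Recolour the chosen X-clusters a and the chosen Y-clusters b. The entries and the vertices from Claim B(3) cover all the required edges at a and b. Only unpinned vertices were changed from μ. ∎

Suppose now that the hypothesis of Claim D fails. If κ ≠ 0, there are no links, so k < 14.

Let κ = 0. For 7 ≤ 7t ≤ k, let n_t be the number of nonempty subsets of {1, …, 7t} having an X-port. Then n₁ ≥ 7. If 7(t+1) ≤ k, all but at most six of these subsets are linked to an index in {7t+1, …, 7t+7}. By Claim C, they give distinct new sets with X-ports. Hence

n_{t+1} ≥ 2n_t − 6, and so n_t ≥ 2^{t−1} + 6.

Distinct sets have distinct entries, so n_t ≤ n. Thus k ≤ 7(log₂ n + 2). This proves Lemma 7 and Proposition 5. ∎

## 6. Lower bounds

For κ = 0, let C′ be the circuit of Section 2, with input set V. For κ = 1, 2, let C′ be an arbitrary circuit, and let V be its set of inputs. Write C′ with binary NAND gates.

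### 6.1 The instance

Start with a copy of H − {a,b}, called the *frame*. To *add a vertex of sort s*, add a new vertex and join it by new paths of length two to the two frame vertices {s_{j,2}, s_{j,1}, s_{j,0}}, for j = 1, 2. We call these its *sort paths*.

These frame vertices lie in B: deleting their facts from left to right gives a walk to the empty type. The same holds for {key′, key}. In the bipartite version they all occur on both sides. There we put vertices of sorts U, L₁, L₂, L₃ on side 1 and the other sorted vertices on side 0, and use the frame vertices of the appropriate side.

Build G by adding the following.

1. A vertex m of sort X with |Ω_X| new leaves, and a vertex m′ of sort Y with |Ω_Y| new leaves.
2. For each input v, a vertex r_v of sort R, and a vertex h_v adjacent to m, to r_v and to the frame vertex {key′, key}.
3. For each input v, a vertex of sort U adjacent to r_v. From it, for each Z, add a path through a vertex of sort F_Z and an unsorted vertex w_v^Z to a vertex of sort Z. Call the two end vertices x_v and y_v.
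4. For each gate γ with inputs γ₁, γ₂, a vertex r_γ of sort R and vertices of sorts L₁, L₂, N, L₃. Join them by the paths r_{γ_j} – L_j – N, for j = 1, 2, and N – L₃ – r_γ.
5. Two further gates that compute the constant 1 from an input. The last of them shares its R-vertex with the output of C′.
6. Only if κ = 0: for all u, v ∈ V, a vertex q_{uv} adjacent to x_u, y_v and r_{u+v}; and for all u ∈ V, a vertex q_u adjacent to x_u, m′ and r_u.

The construction takes polynomial time. Every new vertex is next to a new sorted vertex, and so lies within distance 3 of the copy of B.

**Lemma 8.** If C′ is satisfiable, there is a compaction G → H that is the identity on the frame and sends m to a and m′ to b.

*Proof.* Let ξ be an accepted input. If κ = 0, choose it to be the indicator vector of a subgroup, using (∗).

Ignore the pendant paths, and label the copy of B by itself. Put pick^{ξ(v)} at each h_v, and close under the rules. No new fact reaches the frame. Every sorted vertex receives exactly its intended sort, and every r_v receives R\*.

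The val facts are the true values of the corresponding inputs and gates. Rule 6 agrees with these values: for a subgroup, ξ(u+v) = ξ(u)ξ(v) unless ξ(u) = ξ(v) = 0.

The new vertices with near have the following labels.

| Vertex | Label |
|---|---|
| m, m′ | o_X, o_Y |
| their leaves | ⟨ ⟩ |
| x_v, y_v | o_Z ∪ {out_Z^{ξ(v)}} |
| middle of a sort path of m or m′ | ⟨Z_{j,1}, Z_{j,0}⟩ |
| middle of a sort path of x_v or y_v | ⟨Z_{j,1}, Z_{j,0}, out_Z^{ξ(v)}⟩ |
| w_v^Z | ⟨in_Z^{ξ(v)}, out_Z^{ξ(v)}⟩ |
| h_v | ⟨read, key, pick^{ξ(v)}⟩ |
| q_{uv} | ⟨read, out_X^{ξ(u)}, out_Y^{ξ(v)}⟩ |
| q_u | ⟨read, out_X^{ξ(u)}⟩ |

So the labelling is a model. The neighbours of m have labels in Ω_X, and those of m′ have labels in Ω_Y. Recolour m by a and m′ by b. Recolour their leaves so as to use all of Ω_X and Ω_Y. Extend by the identity on the pendant paths. The leaves cover the edges at a and b, and the frame covers everything else. ∎

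### 6.2 Soundness

Suppose that φ: G → H is a homomorphism that is the identity on the frame. Composing it with the retractions onto H⁻ and B gives a model ψ. By rules 1–4, in ψ:

- every sorted vertex has its intended sort;
- every r_v has R\*;
- every h_v has key;
- all q_{uv} and q_u have read.

**Lemma 9.** If φ is the identity on the frame and φ(m) = a, then C′ is satisfiable.

*Proof.* Each h_v is mapped into Ω_X ∪ {a} and has key. So it has a fact pick^{ξ(v)}. By rules 5, 7 and 9, each r_γ carries the value of γ on the input ξ. The output vertex also carries val¹. By (A1), C′ accepts ξ. ∎

**Lemma 10.** Every surjective homomorphism φ: G → H is the identity on the frame.

*Proof.* Let t_i be the tip of the path at c_i, and let d_{ij} be the distance from c_i to c_j in B. Since B is a retract of H⁻, for i ≠ j we have

dist_H(t_i, t_j) = ℓ_i + ℓ_j + d_{ij} > 4pΔ.

Choose u_i with φ(u_i) = t_i. Homomorphisms do not increase distances, so the u_i are pairwise more than 4pΔ apart.

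Without its pendant paths, G has diameter at most Δ, and each pendant path has length at most 3pΔ. So the u_i lie on distinct pendant paths. Say that u_i lies on path π(i), where π is a permutation. Then

ℓ_i + ℓ_j + d_{ij} ≤ dist_G(u_i, u_j) ≤ ℓ_{π(i)} + ℓ_{π(j)} + d_{π(i)π(j)}.

The two outer expressions have the same sum over all pairs i ≠ j. Hence equality always holds, and each u_i is a tip.

All the d_{ij} are less than Δ, so π(i) + π(j) = i + j for all i ≠ j. Since p ≥ 3, π is the identity.

Thus φ fixes the tips. It maps a shortest frame path from t_i to t_j to a shortest path in H with the same ends. Such a path begins with the whole pendant path at c_i. So φ fixes every pendant path, including its root. ∎

We need one more observation, valid whenever φ is the identity on the frame. It holds because no member of Ω_X or Ω_Y contains a sort.

**(‡)** A new sorted vertex next to a vertex coloured a is itself coloured a, and has sort X. The same holds for b and Y.

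### 6.3 Proof of Theorem 2

The upper bounds are Proposition 5, and all the problems are in NP.

**(a)** Let κ = 0, and let φ be surjective. By Lemma 10, the colours a and b occur on new vertices. By (‡), a occurs on m or on some x_u, and b occurs on m′ or on some y_v.

If φ(x_u) = a, then q_u or some q_{uv} is mapped to a common neighbour of a and b. The only such vertex is ⟨ ⟩, which does not contain read. This is a contradiction, so φ(m) = a. By Lemma 9 and (∗), C is satisfiable.

Conversely, if C is satisfiable, Lemma 8 gives a compaction. Every compaction is surjective, so both problems are β₂P-hard.

**(b)** Let κ = 1. Add edges from m to the frame vertices in Ω_X, and from m′ to those in Ω_Y. The frame, m and m′ now induce a copy of H. By Lemmas 8 and 9, the graph retracts onto this copy exactly when C′ is satisfiable. So Ret(H₁) is NP-hard.

**(c)** Let κ = 2, and let φ be a compaction. By Lemma 10, it is the identity on the frame. Some edge zz′ has φ(z) = a and φ(z′) = ⟨extra⟩.

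Suppose that φ(m) ≠ a. By (‡), z is some x_v or the middle of one of its sort paths. The latter is impossible, because X_{j,1} ∉ o_X. So z = x_v, and z′ is the middle of a sort path or is w_v^X. The first has the fact X_{j,1}, which is not in ⟨extra⟩. The second cannot have extra, by rule 10.

Hence φ(m) = a, and C′ is satisfiable by Lemma 9. Lemma 8 gives the converse, so Comp(H₂) is NP-hard. ∎

## 7. Remaining questions

The Boolean surjective CSP has a dichotomy [5], and Theorem 1 uses four elements. The three-element case remains open.

Some complexity assumption is necessary in Corollary 3, since there are no intermediate problems if P = NP. Under many-one reductions, our examples are intermediate exactly when P ≠ β₂P ≠ NP. I do not know whether P ≠ NP alone yields an intermediate surjective CSP.
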